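\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qpbar}{\bar{\mathbb{Q}}_p}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
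\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\frX}{\mathfrak{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sT}{\mathsf{T}}

\begin{document}

\title[Triple product $p$-adic $L$-functions]{Triple product $p$-adic
$L$-functions of non-CM Hida families are non-zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. Take three cuspidal irreducible components of the
$p$-adic eigencurve, the first ordinary and the other two without complex
multiplication, and suppose that the local root numbers of their triple product
are $+1$ at all finite places. We prove that the central value of the triple
product $L$-function does not vanish identically in the region where the first
weight dominates.

For three Hida families, this shows that the unbalanced triple product $p$-adic
$L$-function is non-zero and that the big diagonal class is non-torsion.
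\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$, an isomorphism $\bC\simeq\Qpbar$ and a positive integer
$N$ not divisible by $p$. We write $\cC_N$ for the eigencurve of tame level $N$
\cite{CM,Buz}, taken over a finite extension of $\bQ_p$ which contains the
values of all Dirichlet characters modulo $N$. Its irreducible components are of
two sorts. The ordinary ones are the Hida families, and they are finite over the
weight space. All the others have infinite degree, by the theorem of
Hattori-Newton \cite{HN} and the halo theorem of Diao-Yao \cite{DY}.

One reason to study these components is that a $p$-adic $L$-function is either
zero or generically non-zero on each of them. Following Greenberg \cite{Gre},
one expects that central values in a self-dual family vanish identically only
when a root number forces them to. Hida families are the hard case of this
problem. They have a bounded number of points over each weight, so averages over
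all newforms do not see them, and self-duality leaves no room for a cyclotomic
twist. In this paper we confirm the expectation for unbalanced triple products.

Let $C$ be a cuspidal irreducible component of $\cC_N$ and let $k\geq 2$. We
denote by $C(k)$ the set of points of $C$ which come from classical cusp forms
of weight $k$ and level $\Gamma_1(Np^n)$, for any $n$. For $x\in C(k)$, the
unitary automorphic representation attached to $x$ has a unique twist $\pi(x)$,
by a character of $p$-power order and conductor, whose central character has
conductor dividing $Np$. This central character is the same for all $x\in C(k)$.

Now take three such components $C_1,C_2,C_3$ and weights
\[
k_2\geq 2,\qquad k_3\geq 2,\qquad k_1=k_2+k_3.
\]
Let $\omega_i$ be the central character belonging to $C_i(k_i)$, and let $\eta$
be a finite order character, unramified outside $Np$, with
$\omega_1\eta^2=\omega_2\omega_3$. For $x_i\in C_i(k_i)$ we have the self-dual
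$L$-function of degree eight
\[
L(s,x_1,x_2,x_3)=L\bigl(s,(\pi(x_1)\otimes\eta)^\vee\times\pi(x_2)\times
\pi(x_3)\bigr).
\]

\begin{thm}\label{main}
Suppose that $C_1$ is ordinary and that $C_2$ and $C_3$ do not have complex
multiplication. Suppose also that the local root numbers of these $L$-functions
are $+1$ at every prime dividing $N$. Let $x_1$ be any point of $C_1(k_1)$.
\begin{enumerate}
\item If $C_2$ and $C_3$ are ordinary, then for all but finitely many
$x_2\in C_2(k_2)$ we have
\[
L(1/2,x_1,x_2,x_3)\neq 0
\]
for all but finitely many $x_3\in C_3(k_3)$.
\item In general, there are infinitely many $x_2\in C_2(k_2)$ for which this
value is non-zero for infinitely many $x_3\in C_3(k_3)$.
\end{enumerate}
\end{thm}

The condition on root numbers is automatic if no prime divides the tame
conductors of all three factors. Nothing is assumed about the residual
representations, and the three components need not be distinct.

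For a triple of Hida families, the central values with $k_1\geq k_2+k_3$ are
interpolated by a three-variable $p$-adic $L$-function \cite{HT,Hsi}. It is the
image of the big diagonal class under a Perrin-Riou map \cite{BSV,DR}. Theorem
\ref{main} implies that the function is non-zero and the class is non-torsion
(see \S\ref{SecApp}). The closest earlier results known to us concern the
opposite situation, where $C_2$ and $C_3$ have complex multiplication by the
same field. There the $L$-function factors, and non-vanishing comes from the
anticyclotomic theorems of Vatsal and Chida-Hsieh \cite{Vat,CH}. Our method does
not treat the balanced $p$-adic $L$-function, nor triples having root number
$-1$ at some finite place, nor the case where $C_2$ or $C_3$ has complex
multiplication.

Here is an outline of the proof. Fix $x_1$ and suppose that the trilinear period
vanishes on $C_2\times C_3$. Since $x_1$ is ordinary, this vanishing is a
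Zariski closed condition in each of the other two variables, not only on the
eigencurve but on the whole big Hecke algebra (Proposition \ref{nullclosed}).
This is the principle behind Loeffler's $p$-adic $L$-functions over universal
deformation spaces \cite{Loe}. The vanishing is also invariant under Galois
conjugation, a fact whose use in non-vanishing problems goes back to Rohrlich
\cite{Roh}.

Galois conjugation does not preserve slopes. By a theorem of Hida \cite{Hid},
the conjugates of a non-CM ordinary component have unboundedly many points over
a weight, as does a component of infinite degree. A rank estimate for completed
cohomology, of the kind used by Emerton-Pa\v{s}k\=unas \cite{EP}, then shows
that their Zariski closure contains a positive proportion of all cusp forms of
level $Np^\infty$. Thus the period vanishes on a product $A\times B$ of two sets
of positive density.

We know very little about $A$ and $B$, but we prove that this cannot happen
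(Theorem \ref{mixing}). The product of the reproducing kernels of $A$ and $B$
defines a measure on the square of the adelic quotient. Translating $x_1$ by
unipotent elements at $p$ and applying Ratner's theorem, we isolate the part of
this measure which lies on Hecke correspondences, and we show that this part has
a positive pairing with $x_1$. Ratner's theorem was brought into non-vanishing
problems by Vatsal and Cornut \cite{Vat,Cor}, and into averages of periods by
Nelson-Venkatesh \cite{NV}. One further step (Lemma \ref{QE}) is a form of
quantum ergodicity for Hecke operators, in the spirit of \cite{AL,BLL}.

\section{Zariski closed sets of cusp forms}

Put $G=\GL_2$. Let $k\geq2$ and let $\omega$ be a finite order Hecke character
of conductor dividing $Np$. We denote by $\frX=\frX(k,\omega)$ the set of
unitary cuspidal representations of $G(\bA)$ with central character $\omega$
which are generated by a newform of weight $k$ and level dividing $Np^\infty$.
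For $\pi\in\frX$, let $a_m(\pi)$ be the Fourier coefficients of this newform.
For $\sigma\in\Aut(\bC)$, let $\pi^\sigma$ be the representation generated by
the conjugate newform.

For $n\geq1$, let $H_n$ be the kernel of $\SL_2(\bZ_p)\to\SL_2(\bZ/p^n)$, and
let $R_n$ be the regular representation of $H_1/H_n$. It has dimension
$p^{3n-3}$.

In this section, $E$ denotes any finite extension of $\bQ_p$ containing the
values of $\omega$. Let $\bT_E$ be the closure, for pointwise convergence, of
the $\cO_E$-span of the functions $a_m:\frX\to\Qpbar$ with $(m,Np)=1$. This is a
compact ring, the big Hecke algebra.

\begin{dfn}
Let $Z$ be a subset of $\frX$.
\begin{enumerate}
\item We call $Z$ \emph{$E$-closed} if it is the zero set of an ideal of
$\bT_E$, and \emph{closed} if it is $E$-closed for some $E$. A finite Boolean
combination of closed sets is \emph{constructible}.
\item We call $Z$ \emph{thin} if $\sum_{\pi\in Z}\dim\pi_p^{H_n}=O(p^{2n})$.
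\end{enumerate}
\end{dfn}

\begin{lem}\label{descent}
An intersection $Z$ of closed sets which is stable under $\Gal(\Qpbar/E)$ is
$E$-closed.
\end{lem}
\begin{proof}
Let $E'\supseteq E$ and let $t\in\bT_{E'}$ vanish on $Z$. Write
$t=\sum e_it_i$, where $(e_i)$ is a basis of $\cO_{E'}$ over $\cO_E$ and
$t_i\in\bT_E$. For $\sigma\in\Gal(\Qpbar/E)$ we have
$t_i(\pi^\sigma)=\sigma(t_i(\pi))$. So for $\pi\in Z$ we get
$\sum\sigma^{-1}(e_i)t_i(\pi)=0$ for all $\sigma$, and every $t_i$ vanishes on
$Z$.
\end{proof}

Put $w(\pi)=2\dim(\pi^{p,\infty})^{K_1(N)}$, a bounded positive integer, and
\[
W_n(Z)=\bigoplus_{\pi\in Z}(\pi_p^{H_n})^{\oplus w(\pi)}.
\]

\begin{prop}\label{rank}
\begin{enumerate}
\item The $E$-closed sets satisfy the descending chain condition.
\item There is an integer $d$ such that $W_n(\frX)$ embeds in $R_n^{\oplus d}$
for every $n$.
\item For any constructible set $Z$ there is an integer $r(Z)\geq0$ such that
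the virtual representation $W_n(Z)-r(Z)R_n$ of $H_1/H_n$ is a difference of
representations of dimension $O(p^{2n})$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\widetilde H^1$ be the completed cohomology of the modular curves of tame
level $K_1(N)$ with coefficients in $\mathrm{Sym}^{k-2}E^2$. It is an admissible
Banach representation of $G(\bZ_p)$, and its invariants under an open subgroup
are the classical cohomology at that level \cite[\S2.2]{Em1},
\cite[Theorem 7.4.2]{Em2}. Let $\Pi$ be the closure of the cuspidal classes
belonging to $\frX$. Hecke operators prime to $Np$ have norm at most one, so
$\bT_E$ acts on $\Pi$. The dual $M$ of the unit ball of $\Pi$ is a finitely
generated module over the Noetherian domain $\Lambda=\cO_E[[H_1]]$, because the
center acts on $\Pi$ by a character.

After extending scalars, $\Pi^{H_n}$ contains $W_n(\frX)$, which proves (2). The
quotient embeds in the Eisenstein cohomology with a fixed central character.
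The latter comes from $O(p^n)$ pairs of characters, each contributing $O(p^n)$
to the dimension. Hence, for an ideal $I\subseteq\bT_E$ with zero set $Z$, the
dual of $(M/IM)_{H_n}[1/p]$ contains $W_n(Z)$ with codimension $O(p^{2n})$, and
it meets $W_n(\frX)$ exactly in $W_n(Z)$. In particular the submodule $IM$
determines $Z$, which proves (1).

By a theorem of Harris \cite[Theorem 1.10]{Har} (see also \cite{BLLS}), every
finitely generated $\Lambda$-module $M'$ of rank $r$ satisfies
\[
\dim_E M'_{H_n}[1/p]=r\,[H_1:H_n]+O(p^{2n}).
\]
Let $r$ be the rank of $M/IM$ and choose a map $\Lambda^r\to M/IM$ with torsion
cokernel. Apply the theorem to $M/IM$ and to this cokernel. We find that the
induced map on $H_n$-coinvariants has, after inverting $p$, a cokernel and hence
a kernel of dimension $O(p^{2n})$. This gives (3) for closed sets. The general
case follows by inclusion and exclusion.
\end{proof}

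The function $r$ is additive on disjoint unions, and $r(Z)=0$ if and only if $Z$
is thin.

\begin{cor}\label{overlap}
Let $A\subseteq\frX(k,\omega)$ and $B\subseteq\frX(k',\omega')$ be constructible
and not thin. There is $c>0$ such that, for every $j\geq1$ and every $n$ which
is large in terms of $j$,
\[
c\leq p^{-3n-3j}\sum_{(\pi,\pi')\in A\times B}
\dim\bigl(\pi_p^{H_n}\otimes{\pi'_p}^{H_n}\bigr)^{H_j}\leq c^{-1}.
\]
\end{cor}
\begin{proof}
For any representation $V$ of $H_1/H_n$ we have
$\dim(R_n\otimes V)^{H_j}=p^{3j-3}\dim V$. Each of $W_n(A)$ and $W_n(B)$ embeds
in a fixed multiple of $R_n$, and contains a direct summand of $R_n$ of
codimension $O(p^{2n})$. Since $w$ is bounded, both inequalities follow.
\end{proof}

For a prime $\ell\mid N$, define the \emph{shape} of $\pi$ at $\ell$ to be the
isomorphism class of $\pi_\ell$ if this is a discrete series, and to be
``principal'' otherwise. Only finitely many shapes occur in $\frX$, since the
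central character is fixed and the conductor at $\ell$ is bounded.

\begin{prop}\label{blocks}
There are finitely many disjoint constructible subsets of $\frX$, none of them
thin, whose union has thin complement and each of which, say $A$, has the
following properties.
\begin{enumerate}
\item The shapes are constant on $A$.
\item Every closed set either contains $A$ or meets it in a thin set.
\end{enumerate}
\end{prop}
\begin{proof}
Choose disjoint non-thin constructible sets $A_1,\ldots,A_s$ with $s$ maximal.
This is possible because $s\leq r(\frX)$. The complement of their union is thin,
and for every constructible $Z$ one of $A_i\cap Z$ and $A_i\setminus Z$ is thin.

Let $\rho_\pi$ be the $p$-adic Galois representation of $\pi$. By the Chebotarev
density theorem, $\pi\mapsto\mathrm{tr}\,\rho_\pi(g)$ lies in $\bT_E$ for each
$g\in\Gal(\bar\bQ/\bQ)$. By local-global compatibility \cite{Car}, fixing the
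supercuspidal support of $\pi_\ell$ is therefore a closed condition. A discrete
series is the only generic representation with its supercuspidal support, so
each shape defines a constructible set. Removing a thin set from $A_i$, we
obtain (1).

Choose $E$ such that every $A_i$ is stable under $\Gal(\Qpbar/E)$. By
Proposition \ref{rank} (1), there is a smallest $E$-closed set $Z_i$ with
$A_i\setminus Z_i$ thin. Let $Z$ be any closed set with $A_i\setminus Z$ thin.
The intersection of its finitely many conjugates over $E$ has the same property,
and it is $E$-closed by Lemma \ref{descent}. Hence $Z\supseteq Z_i$, and the
sets $A_i\cap Z_i$ satisfy (2).
\end{proof}

We fix such subsets and call them the \emph{blocks} of $\frX$.

\section{Galois conjugates of an irreducible component}

\begin{dfn}
A subset $Z\subseteq\frX$ is \emph{small} if there is a number field $F$,
containing the values of $\omega$, such that
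$\{\pi^\sigma\mid\pi\in Z,\ \sigma\in\Aut(\bC/F)\}$ is thin. Otherwise it is
\emph{large}.
\end{dfn}

Finite sets are small, and so are finite unions of small sets.

\begin{prop}\label{large}
Let $C$ be a cuspidal irreducible component of $\cC_N$ and let $k\geq 2$.
\begin{enumerate}
\item If $C$ is ordinary and does not have complex multiplication, then
$\pi(X)$ is large for every infinite subset $X$ of $C(k)$.
\item If $C$ is not ordinary, then $\pi(C(k))$ is large.
\end{enumerate}
\end{prop}
\begin{proof}
For a classical point $x$ of $\cC_N$, let $\epsilon_x$ be the restriction of its
nebentypus to $1+p\bZ_p$. Suppose that $\epsilon_x$ has conductor $p^n$ with
$n\geq2$. Then $\pi(x)_p$ is induced from two characters of conductor $p^n$
whose restrictions to $1+p\bZ_p$ are $\epsilon_x^{\pm1/2}$. Thus
$\dim\pi(x)_p^{H_n}\geq p^n$, and $\pi(x)$ determines the newform of $x$ up to
two possibilities. So it suffices to prove the following for every number field
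$F$: the newforms of the given points with $\epsilon_x$ of conductor $p^n$ have
altogether $D_np^n$ conjugates over $F$, with $D_n$ unbounded.

In case (1) we use Hida's theorem \cite[Theorem 3.3]{Hid}. It says that on an
infinite set of arithmetic points of a fixed weight in an ordinary family
without complex multiplication, the degree of the $U_p$-eigenvalue over
$\bQ(\mu_{p^\infty})$ is unbounded. There are finitely many points for each $n$,
and the Hecke field of $x$ contains $\mu_{p^{n-1}}$. The claim follows.

In case (2), $C$ is not finite over the weight space \cite[Corollary 1.4]{DY},
so it has infinite degree \cite[Theorem 1.1]{HN}. Its image in the spectral
curve is then defined by a Fredholm series with infinitely many non-zero
coefficients. Hence its fibers have unbounded degree over any annulus in its
weight disc.

By \cite[Theorem 1.2]{DY}, over a boundary annulus with coordinate $w$, the
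eigencurve is a disjoint union of pieces which are finite flat over the annulus
and on each of which the slope is a constant multiple of $v_p(w)$. The component
$C$ meets infinitely many pieces. Each non-empty intersection is a union of
irreducible components of the piece, and so maps onto the annulus.

Given $D$, it follows that for every $\epsilon$ of sufficiently large conductor,
$C$ has $D$ points of weight $k$, wild character $\epsilon$ and slope in
$(0,k-1)$. They are classical by \cite{Col}, and a newform accounts for a
bounded number of them. As $\epsilon$ has at least $p^{n-2}/[F:\bQ]$ conjugates
over $F$, the claim follows again.
\end{proof}

\section{Trilinear periods}

From now on we put $\frX_i=\frX(k_i,\omega_i)$ for $i=2,3$, and we fix
$\pi_1=\pi(x_1)\otimes\eta$ as in Theorem \ref{main}. Let
$\bar G=\mathit{PGL}_2$ and $Y=\bar G(\bQ)\backslash\bar G(\bA)$. We write
$\pi^\hol$ for the space of adelic holomorphic forms in $\pi$. All local
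components of these representations are tempered, by Deligne's theorem.

\begin{dfn}
A pair $(\pi_2,\pi_3)\in\frX_2\times\frX_3$ is \emph{null} if
\[
\int_Y\bar\phi_1\phi_2\phi_3=0\qquad\text{for all }\phi_i\in\pi_i^\hol.
\]
It is \emph{admissible} if
$\Hom_{G(\bQ_\ell)}(\pi_{2,\ell}\otimes\pi_{3,\ell},\pi_{1,\ell})\neq0$ for all
$\ell\mid N$. It is \emph{bad} if it is both null and admissible.
\end{dfn}

If a pair is not null, then $L(1/2,\pi_1^\vee\times\pi_2\times\pi_3)\neq0$
\cite{HK,Ich}. By Prasad's theorem \cite{Pra1,Pra2}, the space of local maps is
non-zero exactly when the local root number is $+1$, and this always holds if
one of the three factors is a principal series. In particular, admissibility
depends only on shapes.

A pair is null when products of forms in $\pi_2^\hol$ and $\pi_3^\hol$ have no
component in $\pi_1$. The ring of modular forms of all levels has a
$\bQ$-structure which is preserved by $G(\bA_f)$, up to a twist by a power of
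$|\det|$. So each of the three notions is invariant when an element of
$\Aut(\bC)$ is applied to $\pi_1,\pi_2,\pi_3$ simultaneously.

\begin{prop}\label{nullclosed}
For each $\pi_3\in\frX_3$, the set of $\pi\in\frX_2$ such that $(\pi,\pi_3)$ is
null is closed. The same holds with the indices $2$ and $3$ interchanged.
\end{prop}
\begin{proof}
Twisting $\pi_1$ and $\pi_3$ by the same character, we may assume that $\pi_1$
is generated by an ordinary eigenform, with unit $U_p$-eigenvalue $\alpha$. (The
level and the central character of $\pi_3$ will play no role.) Since $k_1>2$,
the representation $\pi_{1,p}$ is unitarily induced from unitary characters
$(\mu_1,\mu_2)$, where $\mu_1$ is unramified and
$\mu_1(p)=\alpha p^{(1-k_1)/2}$. Let $\lambda_p$ be evaluation at the identity
in this induced model.

For a smooth functional $\lambda^p$ on $\pi_1^{p,\infty}$, let $\lambda$ be the
projection to $\pi_1^\hol$ followed by $\lambda^p\otimes\lambda_p$. This is a
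functional on holomorphic cusp forms of weight $k_1$ with the central character
of $\pi_1$. It is invariant under the upper unipotent subgroup
$U\subseteq G(\bQ_p)$ and under
$P=\left(\begin{smallmatrix}\bZ_p^\times&\bZ_p\\0&1\end{smallmatrix}\right)$. On
$P$-fixed forms it satisfies $\lambda\circ U_p=\alpha\lambda$.

Let $g_\pi\in\pi^\hol$ be the form with $q$-expansion
$\sum_{(m,Np)=1}a_m(\pi)q^m$. We claim that $(\pi,\pi_3)$ is null if and only if
\begin{equation}\label{crit}
\lambda(g_\pi h)=0\quad\text{for all $\lambda^p$ and all $P$-fixed }
h\in\pi_3^\hol.
\end{equation}
One direction is clear. Assume (\ref{crit}). By averaging over $P$, it holds for
all $h$. The space of $g\in\pi^\hol$ with $\lambda(gh)=0$ for all $\lambda^p$
and $h$ is stable under $G(\bA_f^p)$ and under the Borel subgroup at $p$. The
component at $p$ of $g_\pi$ is the characteristic function of $\bZ_p^\times$ in
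the Kirillov model, so this space contains
$\pi^{p,\infty}\otimes C_c^\infty(\bQ_p^\times)$.

Thus the $U$-invariant pairing $\lambda(gh)$ factors through the Jacquet module
of $\pi_p$, and hence also through that of $\pi_{3,p}$. By temperedness, the
eigenvalues of $\diag(p,1)$ on the tensor product of these modules have complex
absolute value at most $p^{-1}$. Its eigenvalue on $\lambda$ has absolute value
$p^{-1/2}$, so the pairing is zero. The projections of all products $gh$
therefore span a proper subrepresentation of $\pi_1^\hol$, and the claim
follows.

Next fix $\lambda^p$ and $h$ as in (\ref{crit}). A holomorphic adelic cusp form
$\phi$ is determined by the coefficients $a(r,t;\phi)$, $r\in\bQ_{>0}$, of its
$q$-expansions on the components through $\diag(t,1)$, $t\in\hat\bZ^\times$. If
$\phi$ is fixed by $P$, they are supported on $r\in\bZ_{(p)}$, and for such $r$
we have $a(r,t;U_p\phi)=a(pr,t';\phi)$ with $t'$ depending only on $t$.

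The forms $g_\pi h$ have a common tame level and a common central character. The
operator $U_p$ lowers the exponent of $p$ in the level, as long as this exceeds
both $1$ and the exponent in the conductor of the central character. So there is
a finite-dimensional space $V$ of $P$-fixed forms such that, for each $\pi$, we
have $U_p^s(g_\pi h)\in V$ for all large $s$. On $V$, write $\lambda$ as a
finite sum $\sum_ib_i\,a(r_i,t_i;\cdot)$ with $r_i\in\bZ_{(p)}$. Then, for each
$\pi$ and all large $s$,
\[
\lambda(g_\pi h)=\alpha^{-s}\sum_ib_i\sum_{(m,Np)=1}
a(p^sr_i-m,t_{i,s};h)\,a_m(\pi),
\]
where $t_{i,s}$ does not depend on $\pi$.

The coefficients of $h$ lie in a finitely generated $\bZ$-module, and $\alpha$
is a $p$-adic unit. Hence $\pi\mapsto\lambda(g_\pi h)$ belongs to $\bT_E[1/p]$
for some $E$. By (\ref{crit}), our set is an intersection of closed sets. It is
stable under $\Aut(\bC/F)$ for a number field $F$, so Lemma \ref{descent} shows
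that it is closed.
\end{proof}

For $\pi_2\in\frX_2$, let $\Bad(\pi_2)$ be the set of $\pi_3\in\frX_3$ which
form a bad pair with $\pi_2$. Define $\Bad(\pi_3)\subseteq\frX_2$ in the same
way.

\begin{cor}\label{badblock}
Let $\pi$ belong to $\frX_2$ or $\frX_3$. Each block of the other set is
contained in $\Bad(\pi)$ or meets it in a thin set. If $\Bad(\pi)$ is large,
then it contains a block.
\end{cor}
\begin{proof}
The first assertion follows from Propositions \ref{blocks} and
\ref{nullclosed}. The set $\Bad(\pi)$ is stable under $\Aut(\bC/F)$ for a number
field $F$. So if it is large then it is not thin, and it meets some block in a
set which is not thin.
\end{proof}

\section{Periods on a product of blocks}

The aim of this section is the following theorem, whose proof does not use that
$\pi_1$ is ordinary.

\begin{thm}\label{mixing}
Let $A\subseteq\frX_2$ and $B\subseteq\frX_3$ be blocks. Then some pair in
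$A\times B$ is not bad.
\end{thm}

We assume throughout the section that every pair in $A\times B$ is bad. Put
$\bG=\bar G(\bA^p)$, the adelic group away from $p$, including the real place.
We normalize Haar measures so that $Y$ and each $\bar G(\bZ_\ell)$ have volume
one, and we view $H_j$ as an open subgroup of $\bar G(\bQ_p)$. Functions with a
unitary central character are regarded as sections of Hermitian line bundles on
$\bar G$. Every product which we integrate will have trivial central character.

For each prime $\ell\neq p$ we choose below a principal congruence subgroup
$K_\ell$, with $K_\ell=G(\bZ_\ell)$ if $\ell\nmid N$. Put $K^p=\prod K_\ell$.
For $\pi\in\{\pi_1\}\cup A\cup B$, let
\[
\Phi_{\pi,\ell}(z)=\sum_e\langle ze,e\rangle,
\]
where $e$ runs over an orthonormal basis of $\pi_\ell^{K_\ell}$. Let
$\Phi_{\pi,\infty}$ be the matrix coefficient of the holomorphic lowest weight
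unit vector, and put $\Phi_\pi=\prod_{v\neq p}\Phi_{\pi,v}$. For $v\neq p$, put
\[
I_v(\pi_2,\pi_3)=\int_{\bar G(\bQ_v)}\Phi_{\pi_1,v}\,
\overline{\Phi_{\pi_2,v}\Phi_{\pi_3,v}}.
\]

\begin{lem}\label{local}
The groups $K_\ell$ can be chosen so that the following holds for each
$v\neq p$. As $(\pi_2,\pi_3)$ runs over $A\times B$, the integrands of $I_v$ are
dominated by a single integrable function, and $I_v$ is bounded below by a
positive constant.
\end{lem}
\begin{proof}
Since $k_1=k_2+k_3$, the integrand at the real place is
$|\Phi_{\pi_1,\infty}|^2$. At a prime $\ell$, each factor is bounded by a
constant times the Harish-Chandra function $\Xi_\ell$ \cite{CHH}, and
$\Xi_\ell^3$ is integrable. For $\ell\nmid N$, the integral is a positive
constant times the local triple product factor at $1/2$ divided by the three
adjoint factors at $1$ \cite[Lemma 2.2]{Ich}. This is bounded below on tempered
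parameters.

Let $\ell\mid N$. For tempered representations, integration of matrix
coefficients defines a positive semi-definite form \cite[Proposition 1.1]{II},
which is non-zero whenever a non-zero invariant trilinear form exists
\cite[Theorem 6.4.1]{SV}. So $I_\ell$ increases as $K_\ell$ shrinks, and for
such a triple it is eventually positive. The shapes of $A$ and $B$ at $\ell$
define compact parameter spaces: a point, or the unitary principal series with
given central character and bounded conductor. An invariant form exists
everywhere on their product, and $I_\ell$ is continuous there by dominated
convergence. The lemma follows by compactness.
\end{proof}

Let $K_A(x,y)=\sum_\phi\phi(x)\overline{\phi(y)}$, where $\phi$ runs over an
orthonormal basis of $\bigoplus_{\pi\in A}(\pi^\hol)^{K^pH_n}$. We suppress $n$
from the notation, and define functions of $g\in G(\bA)$ by
\[
\kappa_A(x)(g)=p^{-3n/2}K_A(x,xg),\qquad \kappa_A^0=\int_Y\kappa_A(x)\,dx.
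\]
We use the same notation for $B$. For a compact set $\Omega\subseteq\bG$, we
write $\|\cdot\|_{\Omega,j}$ for the $L^2$-norm on $\Omega\times H_j$, and put
\[
n_{\Omega,j}(x)=\#\{\gamma\in\bar G(\bQ)\mid
x^{-1}\gamma x\in\Omega\Omega^{-1}\times H_j\}.
\]

\begin{lem}\label{bounds}
There is a constant $c_1$, independent of $n,j,\Omega$ and $x$, such that
\[
K_A(x,x)\leq c_1p^{3n},\qquad
\|\kappa_A(x)\|_{\Omega,j}^2\leq c_1n_{\Omega,j}(x),
\]
and similarly for $B$. As $j\to\infty$, the function $n_{\Omega,j}^{1/2}$
decreases to $1$, uniformly on compact sets and in $L^1(Y)$. In particular,
\begin{equation}\label{window}
\limsup_{j\to\infty}\ \sup_n\|\kappa_A^0\|^2_{\Omega,j}\leq c_1.
\end{equation}
\end{lem}
\begin{proof}
Let $f$ be a cusp form of weight $k$ on $\Gamma(M)$. We have
$\mathrm{Im}(\tau)^k|f(\tau)|^2\ll_k\|f\|^2$ uniformly in $M$, for the
unnormalized Petersson norm. Indeed, we may assume
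$\mathrm{Im}(\tau)\geq\sqrt3/2$. If $\mathrm{Im}(\tau)\leq M$, the unit disc
around $\tau$ maps to the quotient with bounded multiplicity and the mean value
inequality applies. If $\mathrm{Im}(\tau)>M$, apply the maximum principle to
$fe^{-2\pi i\tau/M}$. As $\vol(H_n)\asymp p^{-3n}$, this gives the first
inequality.

The second follows, since $\int_Y|K_A(x,y)|^2dy=K_A(x,x)$ and the fibers of
$g\mapsto xg$ on $\Omega\times H_j$ have at most $n_{\Omega,j}(x)$ elements. For
$x$ in a compact set only finitely many $\gamma$ are counted, and each
$\gamma\neq1$ is excluded for large $j$. Finally, if $x$ lies above $\tau$ in
the standard fundamental domain, then $n_{\Omega,1}(x)$ is at most the number of
integral matrices of bounded determinant which move $\tau$ a bounded distance.
This is $O(\mathrm{Im}(\tau))$, so $n_{\Omega,1}^{1/2}$ is integrable.
\end{proof}

\begin{lem}\label{QE}
For every compact $\Omega\subseteq\bG$,
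\[
\lim_{j\to\infty}\ \sup_n\int_Y\|\kappa_A(x)-\kappa_A^0\|_{\Omega,j}\,dx=0,
\]
and similarly for $B$.
\end{lem}
\begin{proof}
Write $\kappa=\kappa_A$. We may assume $\Omega=\Omega_S\times K^S$, where $S$ is
a finite set of places other than $p$ which contains $\infty$ and the primes
dividing $N$, and $K^S$ is the product of the remaining $\bar G(\bZ_\ell)$,
$\ell\neq p$. Then $\kappa$, restricted to $\Omega\times H_j$, is a function on
$Y/K^S$ with values in a Hilbert space.

Let $\ell\notin S\cup\{p\}$. Let $a_0,\ldots,a_\ell$ represent the cosets in
$K_\ell\,\diag(\ell,1)K_\ell$, and let $b$ run over representatives of the
$\ell(\ell+1)$ cosets in $K_\ell\,\diag(\ell,\ell^{-1})K_\ell$. The
corresponding Hecke operators $T$ and $T'$ satisfy $TT^*=\ell+1+T'$, and $K_A$
is a sum over eigenforms. Hence
\[
\sum_{i,i'}K_A(xa_i,ya_{i'})=(\ell+1)K_A(x,y)+\sum_bK_A(x,yb).
\]
Put $\sT_\ell F(x)=(\ell+1)^{-1}\sum_iF(xa_i)$. Taking $y=xg$ with $g_\ell=1$,
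we obtain
\[
(\ell+1)(\kappa-\sT_\ell\kappa)(x)(g)=
\sum_i\sum_{i'\neq i}\kappa(xa_i)(ga_i^{-1}a_{i'})-\sum_b\kappa(x)(gb).
\]
Let $\Omega_\ell$ be obtained from $\Omega$ by replacing its factor at $\ell$
with the second double coset. For fixed $i$, the elements $a_i^{-1}a_{i'}$ lie
in distinct cosets of that double coset. So the Cauchy-Schwarz inequality gives
\begin{equation}\label{almostinv}
\int_Y\|\kappa-\sT_\ell\kappa\|_{\Omega,j}\leq2\sqrt\ell\,\beta_\ell,\qquad
\beta_\ell=\int_Y\|\kappa\|_{\Omega_\ell,j}.
\end{equation}

Let $\chi_1,\ldots,\chi_e$ be the non-trivial quadratic Hecke characters which
are unramified outside $S\cup\{p\}$; note that $e\geq1$. Fix $\varepsilon>0$.
For each $i$, choose a finite set $\cP_i$ of primes $\ell>100$ outside
$S\cup\{p\}$, with $\chi_i(\ell)=-1$ and
$\sum_{\ell\in\cP_i}1/\ell\geq\varepsilon^{-2}$.

The sets $\Omega_\ell$ are disjoint. Minkowski's inequality and Lemma
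\ref{bounds}, applied to their union, show that
$\sum_{\ell\in\cP_i}\beta_\ell^2\leq4c_1$ for all large $j$ and all $n$. Thus
some $\ell_i\in\cP_i$ satisfies $\ell_i\beta_{\ell_i}^2\leq4c_1\varepsilon^2$.
By (\ref{almostinv}), the operator $\sT=e^{-1}\sum_i\sT_{\ell_i}$ satisfies
\[
\int_Y\|\kappa-\sT\kappa\|_{\Omega,j}=O(\varepsilon).
\]

On the orthogonal complement of the characters in $L^2(Y/K^S)$, the self-adjoint
operator $\sT_\ell$ has norm at most $(\ell^{3/4}+\ell^{1/4})/(\ell+1)\leq1/2$
\cite{GJ}. Since also $\chi_i(\ell_i)=-1$, we have $1-\sT\geq1/(2e)$ on
functions of mean zero, and the same holds for Hilbert space valued functions.

Let $F$ equal $\kappa$ where $n_{\Omega,j}=1$, and zero elsewhere. By Lemma
\ref{bounds}, $F$ is bounded by $c_1^{1/2}$, and for large $j$ it is within
$\varepsilon$ of $\kappa$ in $L^1$. Then $F-\sT F$ is bounded and has $L^1$-norm
$O(\varepsilon)$, so it has $L^2$-norm $O(\varepsilon^{1/2})$. Hence $F$ is
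within $O(e\varepsilon^{1/2})$ of its mean, and the lemma follows.
\end{proof}

We now turn to $\pi_1$. Fix a unit vector in $\pi_{1,p}$, and let $\phi$ run
over an orthonormal basis of the $K^p$-fixed vectors of $\pi_1^\hol$ having this
component at $p$. Put
\[
\Theta(x,y)=\sum_\phi\overline{\phi(x)}\phi(y),
\]
and let $m(x,g)$ be the mean of $\Theta(x',x'g)$ over $x'$ in the
$\SL_2(\bA)$-orbit of $x$. We have
\[
m(x,g)=\sum_\chi\chi(\det x)\sum_\phi\langle g\phi,\phi\otimes\chi\rangle,
\]
where $\chi$ runs over the finitely many characters with
$\pi_1\otimes\chi\simeq\pi_1$. Therefore $\int_Ym(x,z)\,dx=\Phi_{\pi_1}(z)$ for
$z\in\bG$. By temperedness, $m(x,g)$ tends to zero uniformly in $x$ as
$g\to\infty$ in $\bar G(\bA)$.

The map $(x,z)\mapsto(x,xz)$ from $Y\times\bG$ to $Y\times Y$ is injective,
because $\bar G(\bQ)$ embeds in $\bar G(\bQ_p)$. Let $\cD$ be its image. Put
$u(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and
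$a=\diag(p,p^{-1})$, both in $G(\bQ_p)$.

\begin{lem}\label{ratner}
For all $x,y$ in a subset of $Y$ of full measure, the limit
\[
\lim_{s\to\infty}\lim_{r\to\infty}p^{-r}\int_{p^{-r}\bZ_p}
\Theta(xu(t)a^s,yu(t)a^s)\,dt
\]
equals $m(x,z)$ if $y=xz$ with $z\in\bG$, and equals $0$ if $(x,y)\notin\cD$.
\end{lem}
\begin{proof}
By strong approximation and the Howe-Moore theorem, $U$ acts ergodically on
$\SL_2(\bQ)\backslash\SL_2(\bA)$. So for almost every $x$, the orbit
$t\mapsto xu(t)x^{-1}$ is equidistributed in this space. Let $x$ and $y$ both
have this property. If $y=xzu_0$ with $z\in\bG$ and $u_0\in U$, then $zu_0$
commutes with $U$, and the inner limit is $m(x,za^{-s}u_0a^s)$. This equals
$m(x,z)$ if $u_0=1$, and otherwise tends to zero as $s\to\infty$. It remains to
prove that the inner limit is zero when $y\notin x\bG U$.

Put $G_0=\SL_2(\bR)\times\SL_2(\bQ_p)$, and let $x_0$ be the component at
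$\{\infty,p\}$ of a lift of $x$. The function $g\mapsto\phi(xga^s)$ on $G_0$ is
left invariant under a congruence lattice $\Gamma_x$ commensurable with
$x_0^{-1}\SL_2(\bZ[1/p])x_0$. It is bounded, and it has mean zero since its
weight is not zero. Define $y_0$ and $\Gamma_y$ in the same way.

By Ratner's uniform distribution theorem \cite[Theorem 3]{Rat}, there is a
closed subgroup $L\subseteq G_0\times G_0$, containing the diagonal copy of $U$
and meeting $\Gamma_x\times\Gamma_y$ in a lattice of $L$, such that
$(u(t),u(t))$ is equidistributed for the $L$-invariant probability measure $\mu$
on the image of $L$ in $\Gamma_x\backslash G_0\times\Gamma_y\backslash G_0$.

Both marginals of $\mu$ are Haar measure. So each projection of $L$ has positive
measure in $G_0$, and is an open subgroup containing $U$. Such a subgroup is
$G_0$. The kernel of either projection is thus a normal subgroup of the other
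copy of $G_0$. If it is not central, it contains a simple factor of $G_0$, which
acts ergodically on the corresponding quotient. Then $\mu$ is the product
measure, and the inner limit is zero.

Suppose that both kernels are central. Modulo the center, $L$ is then the graph
of a continuous automorphism, which has the form $g\mapsto h^{-1}gh$ with
$h\in\bar G(\bR)\times\bar G(\bQ_p)$. It fixes $U$ pointwise, so $h_p\in U$. As
$L$ meets $\Gamma_x\times\Gamma_y$ in a lattice, the element
$\gamma=x_0hy_0^{-1}$ commensurates $\SL_2(\bZ[1/p])$. A subgroup of finite
index in that group spans $M_2(\bQ)$, so $\gamma\in\bar G(\bQ)$ by the
Skolem-Noether theorem. Now $(x^{-1}\gamma y)_p=h_p\in U$, which means that
$y\in x\bG U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing}]
Consider the line bundle valued measures
\[
\nu_n=p^{-3n}K_A(x,y)K_B(x,y)\,dx\,dy
\]
on $Y\times Y$. By Lemma \ref{bounds} and the Cauchy-Schwarz inequality, both
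marginals of $|\nu_n|$ are at most $c_1dx$. We let $n$ run through a subsequence
along which $\nu_n$ converges weakly to a measure $\nu$. The marginals of
$|\nu|$ satisfy the same bound.

For $g\in G(\bQ_p)$, the integral $\int\Theta(xg,yg)\,d\nu_n$ is a sum of
squared absolute values of periods attached to pairs in $A\times B$. So it is
zero. Since cusp forms vanish at infinity, the same holds for $\nu$. By Lemma
\ref{ratner} and dominated convergence,
\begin{equation}\label{vanish}
\int_\cD m(x,z)\,d\nu=0.
\end{equation}

For a bounded function $\psi$ on $\bG$ put, whenever the integral converges,
\[
Q_{j,n}(\psi)=\int_{\bG\times H_j}\psi(z)\,\Phi_{\pi_1}(z)\,
\kappa_A^0(zh)\,\kappa_B^0(zh)\,dz\,dh.
\]
We claim that for $\psi$ continuous with compact support $\Omega$,
\begin{equation}\label{compare}
\lim_{j\to\infty}\limsup_{n\to\infty}
\Bigl|Q_{j,n}(\psi)-\int_\cD\psi(z)m(x,z)\,d\nu\Bigr|=0.
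\end{equation}

To see this, take a continuous $\psi':Y\to[0,1]$ with compact support. For large
$j$ we have $n_{\Omega,j}=1$ on this support. Let $s_j$ be the push-forward of
$\psi'(x)\psi(z)m(x,z)$ under the map $(x,z,h)\mapsto(x,xzh)$ from
$Y\times\bG\times H_j$ to $Y\times Y$. The $s_j$ are continuous, compactly
supported and uniformly bounded. They converge pointwise to $\psi'\psi m$ on
$\cD$ and to zero elsewhere. Hence
$\int_\cD\psi'\psi m\,d\nu=\lim_j\lim_n\int s_j\,d\nu_n$, where
\[
\int s_j\,d\nu_n=\int_Y\int_{\bG\times H_j}\psi'(x)\psi(z)m(x,z)\,
\kappa_A(x)(zh)\,\kappa_B(x)(zh)\,dz\,dh\,dx.
\]
By Lemmas \ref{bounds} and \ref{QE}, we may replace $\kappa_A(x)$ and
$\kappa_B(x)$ by $\kappa_A^0$ and $\kappa_B^0$, with an error tending to zero as
$j\to\infty$ uniformly in $n$. By (\ref{window}) and the bound on the marginals,
replacing $\psi'$ by $1$ then changes each side by $O(\int_Y(1-\psi'))$. This
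proves (\ref{compare}).

Next we expand $Q_{j,n}$ spectrally. The definition of $K_A$ gives
\[
\kappa_A^0(zh)=p^{-3n/2}\sum_{\pi\in A}
\overline{\Phi_\pi(z)\,\mathrm{tr}(h\mid\pi_p^{H_n})}.
\]
Therefore
\begin{equation}\label{spectral}
Q_{j,n}(\psi)=\sum_{(\pi_2,\pi_3)\in A\times B}q(\pi_2,\pi_3)
\int_\bG\psi\,\Phi_{\pi_1}\overline{\Phi_{\pi_2}\Phi_{\pi_3}},
\end{equation}
with the non-negative weights
\[
q(\pi_2,\pi_3)=p^{-3n}\vol(H_j)
\dim\bigl(\pi_{2,p}^{H_n}\otimes\pi_{3,p}^{H_n}\bigr)^{H_j}.
\]
By Corollary \ref{overlap}, there is $c_2>0$ such that
$c_2\leq\sum q\leq c_2^{-1}$ for all $j$ and all large $n$.

Let $S$ be a finite set of places other than $p$ which contains $\infty$ and the
primes dividing $N$. Let $\psi_S$ be the characteristic function of the open
subgroup $\bG_S=\prod_{v\in S}\bar G(\bQ_v)\times K^S$. Let $\xi(S)$ be the
supremum of $|m(x,z)|$ over $x\in Y$ and $z\in\bG\setminus\bG_S$. It tends to
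zero as $S$ increases. By Lemma \ref{local}, the sum (\ref{spectral}) is, on
$\bG_S$, the integral of a function dominated independently of $j$ and of large
$n$. So (\ref{compare}) also holds for $\psi_S$, and (\ref{vanish}) yields
\begin{equation}\label{upper}
\limsup_{j\to\infty}\limsup_{n\to\infty}Q_{j,n}(\psi_S)\leq c_1\xi(S).
\end{equation}

We finish by bounding $Q_{j,n}(\psi_S)=\sum q\prod_{v\in S}I_v$ from below,
independently of $S$. Fix a compact neighborhood $\Omega_\infty$ of the identity
in $\bar G(\bR)$, and let $\Omega_0\subseteq\bG$ be the product of
$\Omega_\infty$ and the image of $K^p$. Then
\[
\int_{\Omega_0}\Phi_{\pi_1}\overline{\Phi_{\pi_2}\Phi_{\pi_3}}
=c_3\,\Phi_{\pi_2}(1)\Phi_{\pi_3}(1)
\]
for a constant $c_3>0$, and the $\Phi_{\pi_i}(1)$ are bounded positive integers.
Choose $S_0$ with $c_1\xi(S_0)\leq c_2c_3/2$. For $S\supseteq S_0$, let
$\psi^*_S$ be the characteristic function of
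$\Omega_0\cdot\prod_{\ell\in S\setminus S_0}\bar G(\bQ_\ell)$. Then
\[
Q_{j,n}(\psi_S^*)=c_3\sum q\,\Phi_{\pi_2}(1)\Phi_{\pi_3}(1)
\prod_{\ell\in S\setminus S_0}I_\ell.
\]
All terms are non-negative. Applying Lemma \ref{local} at the places of $S_0$,
we get $Q_{j,n}(\psi_S)\geq\delta\,Q_{j,n}(\psi_S^*)$ for some $\delta>0$ which
does not depend on $S$, $j$ or $n$.

The set $\Omega_0$ contributes at least $c_2c_3$ to $Q_{j,n}(\psi^*_S)$. On the
rest of the support of $\psi_S^*$ we have $|\Phi_{\pi_1}|\leq\xi(S_0)$. By the
domination noted above, we may replace this rest by a compact subset with an
arbitrarily small error. The Cauchy-Schwarz inequality and (\ref{window}) then
show that it contributes at most $c_1\xi(S_0)$ in the limit. Thus
\[
\liminf_{j\to\infty}\liminf_{n\to\infty}Q_{j,n}(\psi_S)\geq\delta c_2c_3/2
\]
for every $S\supseteq S_0$. For large $S$ this contradicts (\ref{upper}).
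\end{proof}

\section{Proof of the main theorem}

We first show that the set
\[
Z=\{\pi_2\in\frX_2\mid\Bad(\pi_2)\text{ is large}\}
\]
is small. Suppose that it is large. By Corollary \ref{badblock}, $\Bad(\pi_2)$
contains a block for each $\pi_2\in Z$. There are finitely many blocks, so we
can find a block $B\subseteq\frX_3$ and a large subset $Z'\subseteq Z$ such that
all pairs in $Z'\times B$ are bad.

For each $\pi_3\in B$, the set $\Bad(\pi_3)$ contains $Z'$, and hence contains a
block. Since $B$ is not thin, there are a block $A\subseteq\frX_2$ and a
non-thin subset $B'\subseteq B$ such that all pairs in $A\times B'$ are bad. For
$\pi_2\in A$, the set $\Bad(\pi_2)$ now meets $B$ in a non-thin set, so it
contains $B$. Thus all pairs in $A\times B$ are bad, contrary to Theorem
\ref{mixing}.

Under the hypothesis of Theorem \ref{main}, every pair $(\pi(x_2),\pi(x_3))$ is
admissible. If $L(1/2,x_1,x_2,x_3)=0$, the pair is null and therefore bad. So
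when $\pi(x_2)\notin Z$, the points $x_3$ at which the central value vanishes
have small image in $\frX_3$.

By Proposition \ref{large}, for $i=2,3$, a subset of $C_i(k_i)$ with small image
is finite if $C_i$ is ordinary, and it has infinite complement in all cases.
Applying this to $\{x_2\mid\pi(x_2)\in Z\}$, and then to the set of $x_3$ just
described, we obtain both parts of Theorem \ref{main}. \qed

\section{Application}\label{SecApp}

Let $\mathbf F=(\mathbf f,\mathbf g,\mathbf h)$ be a triple of primitive
cuspidal Hida families, with scalars extended so that the completed tensor
product $\mathcal R$ of their coefficient rings is a domain. Assume the
hypotheses of \cite[Theorem A]{Hsi}:
\begin{itemize}
\item the product of the branch characters is an even power of the
Teichm\"uller character;
\item the greatest common divisor of the tame conductors is square-free;
\item all local root numbers at finite places are $+1$;
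\item the residual representation of $\mathbf f$ is absolutely irreducible and
$p$-distinguished.
\end{itemize}
That theorem provides an element $\cL^{\mathbf f}_{\mathbf F}\in\mathcal R$. At
each arithmetic point with $k_1+k_2+k_3$ even and $k_1\geq k_2+k_3$, its square
is the product of the central value, a modified Euler factor at $p$ and a
non-zero constant. By temperedness, the modified Euler factor is non-zero when
the three components at $p$ are principal series. For given weights this
excludes only finitely many points of each family. Theorem \ref{main} (1)
therefore gives the following.

\begin{cor}\label{CorL}
If $\mathbf g$ and $\mathbf h$ do not have complex multiplication, then
$\cL^{\mathbf f}_{\mathbf F}\neq0$. Moreover, it remains non-zero when
$\mathbf f$ is specialized at any arithmetic point of weight at least $4$.
\end{cor}

In particular, the central values are non-zero throughout the region
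$k_1\geq k_2+k_3$, away from a hypersurface of $\mathrm{Spec}(\mathcal R)$.

Bertolini-Seveso-Venerucci and Darmon-Rotger attach to $\mathbf F$ and a choice
of test vectors a class in the balanced Selmer group of the self-dual triple
product, which interpolates diagonal cycles \cite{BSV,DR}. Their reciprocity law
\cite[Theorem A]{BSV} says that an $\mathcal R$-linear Perrin-Riou map sends
this class to the $\mathbf f$-unbalanced $p$-adic $L$-function of the same test
vectors. For the test vectors of \cite{Hsi}, the latter is a non-zero multiple
of $\cL^{\mathbf f}_{\mathbf F}$.

\begin{cor}
In the situation of Corollary \ref{CorL}, assume also the standing hypotheses of
\cite{BSV}. Then the big diagonal class attached to Hsieh's test vectors is not
$\mathcal R$-torsion.
\end{cor}

\end{document}
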